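\documentclass{amsart}
\usepackage{amssymb}

\def\CC{{\mathbf C}}
\def\PP{{\mathbf P}}
\def\L{\mathbf{L}}
\def\OO{{\mathcal O}}
\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\I{\mathcal{I}}
\def\HH{\mathcal{H}}
\def\SS{\mathcal{S}}
\def\bH{\mathbb{H}}
\def\bN{\mathbb{N}}
\def\bT{\mathbb{T}}
\def\bU{\mathbb{U}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\sat}{\mathrm{sat}}
\newcommand{\heading}[1]{\medskip\noindent{\bf #1}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremalpha}{Theorem}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{proposition}[theorem]{Proposition}
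\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Euler characteristic one and products of theta divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $X$ be a smooth complex projective variety of dimension $d\ge 1$ and irregularity $q$, and suppose that the Albanese mapping
\[ a : X \lra A = \Alb(X) \]
is generically finite onto its image $Y$. Then $\chi(\omega_X)\ge 0$ by \cite{gl1}, and Ein and Lazarsfeld \cite{el} showed that $\chi(\omega_X)\ge 1$ unless $Y$ is fibered by tori. The value $1$ is attained by smooth models of theta divisors\footnote{By a theta divisor we mean an irreducible divisor, of positive dimension, that defines a principal polarization on an abelian variety.} and of their products. Pareschi conjectured that there are no other examples; see the introduction to \cite{tirabassi}.

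The conjecture is known for surfaces \cite{beauville}, \cite{hp1}, \cite{pirola}, for $q=2d$ \cite{hp2}, and for $q=2d-1$ \cite{jlt}. When the cohomological support loci of $\omega_X$ are small, $X$ is birational to a single theta divisor \cite{hacon1}, \cite{lp}, \cite{blnp}, \cite{pareschi}. Jiang, Lahoz and Tirabassi \cite{jlt} proved the conjecture under the assumption that $Y$ is smooth in codimension one, and they report that Pareschi had independently treated the case when $Y$ is normal. They left open whether this assumption can be dropped, and the question was taken up again in \cite[\S4]{cjt}.

We prove the conjecture in general.

\begin{theoremalpha}\label{A}
Assume that $Y$ is not fibered by tori and that $\chi(\omega_X)=1$. Then $X$ is birational to a product of theta divisors.
\end{theoremalpha}

\noindent
This leads to a classification of subvarieties of abelian varieties with Euler characteristic one, whatever their singularities.

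\begin{corollaryalpha}\label{B}
Let $Y'$ be a positive-dimensional subvariety of an abelian variety $A'$, and let $X$ be a desingularization of $Y'$. Then $\chi(\omega_X)=1$ if and only if there are theta divisors $\Theta_i\subset A_i$ and a homomorphism $A_1\times\dots\times A_r\to A'$ that maps $\Theta_1\times\dots\times\Theta_r$ birationally onto a translate of $Y'$.
\end{corollaryalpha}

As in \cite{pareschi}, the starting point is that the Fourier--Mukai transform of $\OO_X$ is a twisted ideal sheaf. By \cite{gl2} and \cite{lp}, this ideal has a linear resolution at every point of the dual abelian variety. Since it has rank one, two things follow: every twisted canonical map of $X$ factors through the Gauss map, and the exterior modules of twisted holomorphic forms are indecomposable. The first fact splits $Y$ into a sum of divisors in abelian subvarieties. In the case of a divisor, we compare the second fact with the decomposition of these modules under the monodromy of a fibration. This rules out all positive-dimensional cohomological support loci, and no information about the singularities of $Y$ is needed.

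The background is collected in \S1, and the reduction to divisors occupies \S2. The monodromy decomposition is set up in \S3 and applied in \S4. In \S5 we deduce Theorem \ref{A} and Corollary \ref{B}.

\section{Preliminaries}

In \S\S1--4 we assume that $X$ satisfies the hypotheses of Theorem \ref{A}, and we blow it up whenever this is convenient. A point is called general if it lies outside a countable union of proper closed subsets.

A subvariety of an abelian variety is not fibered by tori if and only if its stabilizer is finite, and if and only if it is of general type \cite[Theorem 10.9]{ueno}. In particular $q>d$. By \cite[Lemma 1.3]{jlt}, the map $a:X\to Y$ is birational. The stabilizer of $Y$ is in fact trivial: it acts freely on a suitable desingularization, so its order divides $\chi(\omega_X)=1$.

Set
\[ V = H^0(A,\Omega^1_A), \qquad W=H^1(A,\OO_A)=\overline V, \qquad \widehat A=\mathrm{Pic}^0(A). \]
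A quotient $C=A/B$ by an abelian subvariety determines subspaces $V_C\subset V$ and $W_C\subset W$, and an abelian subvariety $\widehat C\subset\widehat A$. We view points of $\widehat A$ both as line bundles and as unitary local systems, and we omit pullbacks from the notation.

\heading{The derivative complex.}
Let $R=\Sym W^\vee$, with homogeneous maximal ideal $\frakm$. For $\alpha\in\widehat A$, cup product defines a linear complex
\[ \L_\alpha:\quad 0\lra R\otimes H^0(X,\alpha)\lra R\otimes H^1(X,\alpha)\lra\cdots\lra R\otimes H^d(X,\alpha)\lra 0. \]
Let $\mathcal P$ be the Poincar\'e bundle on $X\times\widehat A$. We use the following facts.
\begin{enumerate}
\item[(a)] For $i>0$, the set $\{\alpha\mid H^{d-i}(X,\alpha)\ne0\}$ is a finite union of torsion translates of abelian subvarieties \cite{gl2}, \cite{simpson}. These have codimension at least $i+1$, because $Y$ is not fibered by tori \cite{el}, \cite[Lemma 1.1]{jlt}.
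\item[(b)] One has $R^jp_{2*}\mathcal P=0$ for $j\ne d$ \cite{hacon2}. In view of (a), the sheaf $\F=R^dp_{2*}\mathcal P$ is torsion-free of rank $\chi(\omega_X)=1$ \cite[Corollary 3.2]{pp}.
\item[(c)] In exponential coordinates centered at $\alpha$, the complex $\L_\alpha$ computes the analytic stalks of the sheaves $R^jp_{2*}\mathcal P$ \cite[Theorem 3.2]{gl2}.
\item[(d)] If $\alpha$ is a general point of a translate of $\widehat C$, then $W_C$ acts by zero on $H^*(X,\alpha)$ \cite{gl1}. Indeed, the dimensions of these groups are constant near $\alpha$ along the translate, so all classes deform to first order.
\end{enumerate}

By (b), $\F$ is the product of a line bundle and the ideal sheaf $\I$ of a subscheme $Z\subset\widehat A$ of codimension at least two. As in \cite[Proposition 1.1]{lp}, it follows from (c) that $\L_\alpha$ is the minimal free resolution of a homogeneous ideal $I_\alpha\subseteq R$, generated in a single degree, whose zero locus has codimension at least two. Near $\alpha$, the ideal $\I$ is generated by $I_\alpha$, since two ideals of this kind in a factorial ring are equal as soon as they are isomorphic. If $\alpha\notin Z$, then $I_\alpha=R$, so that $h^d(X,\alpha)=1$ and $H^j(X,\alpha)=0$ for $j<d$.

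\begin{lemma}\label{ass}
Let $\frakp$ be an associated prime of $R/I_\alpha$, of height $k\ge2$. Then the zero locus of $\frakp$ is $W_C$, where $C=A/B$ and $\dim B=k$. The translate $\alpha\otimes\widehat C$ contains a torsion point, and
\[ H^{d-k+1}(X,\alpha\otimes\beta)\ne0\quad\text{for all }\beta\in\widehat C. \]
\end{lemma}

\begin{proof}
By the Auslander--Buchsbaum formula, $I_\alpha$ has projective dimension at least $k-1$ at every zero $w$ of $\frakp$. For small $w$, the complex $\L_{\alpha\otimes\exp w}$ gives a minimal resolution of this stalk, and so $H^{d-k+1}(X,\alpha\otimes\exp w)\ne0$. By (a), this non-vanishing defines a finite union of torsion translates of codimension at least $k$. The zero locus of $\frakp$ must therefore be the tangent space to one of them.
\end{proof}

It will be convenient to work with the holomorphic forms
\[ P_\alpha=\bigoplus_j P^j_\alpha,\qquad P^j_\alpha=H^0(X,\Omega^j_X\otimes\alpha). \]
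They form a graded module over $E=\Lambda^\bullet V$, which is complex conjugate to the $\Lambda^\bullet W$-module $H^*(X,\alpha^{-1})$.

\begin{lemma}\label{module}
\begin{enumerate}
\item[(i)] For general $v\in V$, the space $P^d_\alpha/v\wedge P^{d-1}_\alpha$ is one-dimensional. If $\alpha=\OO$, this holds for all $v$ outside a finite union of subspaces $V_C\ne V$.
\item[(ii)] The graded $E$-module $P_\alpha$ is indecomposable.
\end{enumerate}
\end{lemma}

\begin{proof}
The space in (i) is conjugate to the fiber of the module $I_{\alpha^{-1}}$ at $\bar v$, so (i) follows from Lemma \ref{ass}. For (ii), we use that a decomposition of the exterior module splits the linear complex, as in \cite[\S2]{lps}. Each non-zero summand of $\L_{\alpha^{-1}}$ is a minimal free resolution of a non-zero summand of $I_{\alpha^{-1}}$. But an ideal in $R$ is indecomposable.
\end{proof}

\heading{The Gauss map.}
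For a smooth point $y$ of a subvariety of $A$, we write $T_y\subset T_0A$ for the tangent space and $N_y\subset V$ for the conormal space. For $v\in N_y$, the second fundamental form $\II_v$ is the Hessian at $y$ of a local primitive of $v$. Let $\Lambda=\{(y,v)\mid v\in N_y\}$. Its tangent space at $(y,v)$ consists of the pairs $(\xi,\dot v)\in T_y\oplus V$ with
\begin{equation}\label{tangent}
\dot v|_{T_y}+\II_v(\xi,-)=0.
\end{equation}
Thus the projection $\Lambda\to V$ is \'etale exactly where $\II_v$ is nondegenerate. The next lemma is well known; see for instance \cite{weissauer}.

\begin{lemma}\label{gauss}
For a subvariety with finite stabilizer, $\II_v$ is nondegenerate at a general point of $\Lambda$. In particular, $\Lambda\to V$ is dominant, and the Gauss map $y\mapsto T_y$ is an immersion at a general point.
\end{lemma}

\begin{proof}
Otherwise the fiber of $\Lambda\to V$ through a general point $(y,v)$ contains a curve. The form $v$ vanishes along this curve, and hence on the abelian subvariety $B\ne0$ that it generates. As there are only countably many such $B$, one of them satisfies $N_y\subset V_{A/B}$ for all $y$. Then $B$ lies in the stabilizer, a contradiction.
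\end{proof}

The lemma applies to $Y$. It also applies to the components of a general fiber of $Y\to A/B$, since these are again of general type. For $x\in X$ at which $a$ is an immersion, we write $T_x$ and $N_x$ for the corresponding spaces. When $Y$ is a divisor, the Gauss map is a generically finite map $\gamma:X\dashrightarrow\PP(V)$ onto the space of lines in $V$.

\begin{lemma}\label{birational}
Assume that $Y$ is a divisor, and let $p:X\to C$ be the map to a non-zero quotient of $A$. Then $(\gamma,p):X\dashrightarrow\PP(V)\times C$ is birational onto its image.
\end{lemma}

\begin{proof}
Let $\phi:X\to X_1$ be the induced generically finite morphism onto a smooth projective model of the image. The endomorphism $\epsilon=(\deg\phi)^{-1}\phi^*\phi_*$ of $V$ is a projector whose image $\phi^*H^0(X_1,\Omega^1)$ contains $V_C\ne0$.

Let $x\in X$ be general and $v\in N_x$. All points of $\phi^{-1}(\phi(x))$ have the same conormal line, so $v$ vanishes at all of them. Hence $\phi_*v$ vanishes at $\phi(x)$, and $\epsilon(v)\in N_x$. A general vector of $V$ is therefore an eigenvector of $\epsilon$, which forces $\epsilon=\mathrm{id}$.

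It follows that $A\to\Alb(X_1)$ is an isogeny. If $\deg\phi>1$, then some non-zero element of its finite kernel translates a dense subset of $Y$ into $Y$. This is impossible, because $Y$ has trivial stabilizer.
\end{proof}

\section{Reduction to the case of divisors}

\begin{proposition}\label{split}
Assume that $q\ge d+2$. Then $Y$ is birational to a product $F_1\times\dots\times F_r$ with $r\ge2$, where each $F_i$ is a positive-dimensional divisor of general type in an abelian subvariety $B_i\subset A$.
\end{proposition}

\begin{proof}
Fix a general point $x\in X$, and view $v\mapsto\det\II_v$ as a polynomial on $N_x$. It has degree $d$, and is non-zero by Lemma \ref{gauss}.

\emph{Step 1: the determinant is a product of linear forms.} Let $D\subset V$ be the finite union of subspaces in Lemma \ref{module}(i). Over $V\smallsetminus D$, the spaces $P^d_\OO/v\wedge P^{d-1}_\OO$ form a line bundle. If $v\in N_x\smallsetminus D$, then evaluation of $d$-forms at $x$ factors through this line, and it is non-zero on $\Lambda^dV$. Consequently the kernel of
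\[ \Lambda^dV\lra P^d_\OO/v\wedge P^{d-1}_\OO \]
is the hyperplane of forms that vanish on $T_x$. This shows that near $(x,v)$, the map $(y,v')\mapsto T_y$ on $\Lambda$ is a holomorphic function of $v'$ alone. By \eqref{tangent}, a null vector of $\II_v$ would then be killed by the differential of the Gauss map, contrary to Lemma \ref{gauss}. So $\det\II$ has no zeros on $N_x\smallsetminus D$.

Since $Y$ has finite stabilizer, $N_x$ is not contained in $D$. Therefore
\[ \det\II=\ell_1^{n_1}\cdots\ell_r^{n_r},\qquad \ker\ell_i=N_x\cap V_{A/B_i}, \]
where the $\ell_i$ are pairwise non-proportional linear forms and $n_i>0$. The abelian subvarieties $B_i$ come from a finite list, so the same ones work for all $x$ in a Zariski open set.

\emph{Step 2: the tangent space splits.} Let $Y_i$ be the image of $Y$ in $A/B_i$. Its conormal space is $\ker\ell_i$. Enlarging $B_i$ by the connected stabilizer of $Y_i$ does not change this space, so we may assume that $Y_i$ has finite stabilizer. The fibers of $Y\to Y_i$ are divisors in translates of $B_i$, with tangent space
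\[ K_i=T_x\cap T_0B_i,\qquad \dim K_i=\dim B_i-1. \]

For $v\in\ker\ell_i$, the form $\II_v$ is pulled back from $Y_i$. It therefore has $K_i$ in its kernel, and for general such $v$ it is nondegenerate on $T_x/K_i$, by Lemma \ref{gauss}. For $v_0\in N_x\smallsetminus\ker\ell_i$, the restriction of $\II_{v_0}$ to $K_i$ is the second fundamental form of the fiber, which is nondegenerate by the same lemma. Hence $\det(\II_v+t\,\II_{v_0})$ vanishes to order exactly $\dim K_i$ at $t=0$. Thus $n_i=\dim K_i$, and $\sum\dim K_i=d$.

For $i\ne j$ we have $N_x=\ker\ell_i+\ker\ell_j$, and so
\begin{equation}\label{orth}
\II_v(K_i,K_j)=0\quad\text{for all }v\in N_x.
\end{equation}
As a general $\II_v$ is nondegenerate on each $K_i$, we conclude that $T_x=\bigoplus K_i$.

\emph{Step 3: the variety splits.} The argument is the holomorphic version of a lemma of Moore \cite{moore}. Let $\xi_i$ and $\xi_j$ be local vector fields in $K_i$ and $K_j$, with $i\ne j$, viewed as functions with values in $T_0A$. The derivative $\partial_{\xi_j}\xi_i$ takes values in $T_0B_i$, and by \eqref{orth} it is tangent to $Y$. It therefore lies in $K_i$, and $[K_i,K_j]\subset K_i\oplus K_j$.

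Each $K_i$ is integrable, so every sum of the $K_i$ is integrable. Choose local product coordinates $(y_1,\dots,y_r)$ adapted to this decomposition, and let $z$ be a local lift of $a$ to $T_0A$. For $i\ne j$, the mixed derivatives $\partial_{y_i}\partial_{y_j}z$ lie in $K_i\cap K_j=0$. Hence $z$ is a sum of functions of the individual $y_i$. After a translation, it follows that
\[ Y=F_1+\dots+F_r, \]
where $F_i\subset B_i$ is a translate of a component of a general fiber of $Y\to Y_i$. We have $r\ge2$, since otherwise $Y$ would lie in an abelian subvariety of dimension $d+1<q$.

Finally, suppose that a general point $y\in Y$ is written as $\sum x_i=\sum x_i'$, with $x_i,x_i'\in F_i$. Both $y-x_i+F_i$ and $y-x_i'+F_i$ are then equal to the unique component through $y$ of the fiber of $Y\to Y_i$. So $x_i-x_i'$ stabilizes $F_i$, hence also $Y$, and must be zero. The addition map $\prod F_i\to Y$ is therefore birational.
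\end{proof}

\section{Decomposition of the module of holomorphic forms}

In this section and the next, we assume that $q=d+1$. Let $B\subseteq A$ be an abelian subvariety of dimension $k\ge2$, and set
\[ C=A/B,\qquad c=\dim C=d-k+1. \]
The case $B=A$ is allowed. Let $dz_C$ be a generator of $\Lambda^cV_C$.

The map $p:X\to C$ is surjective, because $Y+B=A$. It is smooth over a Zariski open set $C^0$, which we shrink as needed. Let
\[ X^0=p^{-1}(C^0)\stackrel{f}{\lra}S\stackrel{h}{\lra}C^0 \]
be the Stein factorization. The map $h$ is finite \'etale, so every tangent space of $S$ is identified with $T_0C$. A general fiber $F$ of $f$ maps birationally onto a divisor of general type in a translate of $B$.

\heading{Isotypic components.}
Fix a torsion point $\tau\in\widehat A$. The local system $\bH^j_\tau=R^jf_*\tau$ is a polarizable complex variation of Hodge structure on $S$, with Hodge bundle $\HH^{j,0}_\tau=f_*(\Omega^j_{X^0/S}\otimes\tau)$. We drop $\tau$ from the notation when it is trivial. By \cite[1.12--1.13]{deligne2},
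\[ \bH^j_\tau=\bigoplus_{\bU}\ \bU\otimes\Hom(\bU,\bH^j_\tau), \]
where $\bU$ runs over irreducible local systems. Each $\bU$ that appears carries a polarizable variation of Hodge structure, unique up to renumbering. The decomposition respects the Hodge structures and is orthogonal for the Hodge metric.

Let $\E_\bU$ be the smallest non-zero step in the Hodge filtration of $\bU$. Let $P^j_\bU$ be the space of morphisms $\bU\to\bH^j_\tau$ that carry $\E_\bU$ into $\HH^{j,0}_\tau$. Then
\begin{equation}\label{isotypic}
\HH^{j,0}_\tau=\bigoplus_\bU\ P^j_\bU\otimes\E_\bU.
\end{equation}
Wedge product on the fibers makes $P_\bU=\bigoplus_jP^j_\bU$ a graded $E$-module. We say that $\bU$ \emph{occurs} if $P_\bU\ne0$. In that case $P_\bU^{k-1}\ne0$, since $V$ generically spans the cotangent bundle of $F$.

For such $\bU$, let $\SS_\bU$ be the following sheaf on $C$. Its sections over an open set $\Omega$ are the holomorphic sections of $\E_\bU$ over $h^{-1}(\Omega\cap C^0)$ that are square integrable near each point of $\Omega$, for the Hodge metric and the flat volume form of $C$.

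\begin{lemma}\label{decomposition}
\begin{enumerate}
\item[(i)] One has $p_*(\omega_X\otimes\tau)\cong\bigoplus_\bU P_\bU^{k-1}\otimes\SS_\bU$. In particular, each $\SS_\bU$ is coherent.
\item[(ii)] For every $\beta\in\widehat C$, the rule $\varphi\otimes s\mapsto\varphi(s)\wedge dz_C$ defines an isomorphism of $E$-modules, raising degrees by $c$,
\[ \bigoplus_\bU\ P_\bU\otimes H^0(C,\SS_\bU\otimes\beta)\ \cong\ \{\psi\in P_{\tau\otimes\beta}\mid V_C\wedge\psi=0\}. \]
In top degree, this is an orthogonal decomposition of $P^d_{\tau\otimes\beta}$.
\item[(iii)] Exactly one of the $\bU$ that occur satisfies $H^0(C,\SS_\bU\otimes\beta)\ne0$ for general $\beta$. For this $\bU$ and general $\beta$, the space of sections is one-dimensional, and \textnormal{(ii)} gives $P_\bU\cong P_{\tau\otimes\beta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A twisted holomorphic form on $X^0$ is killed by $V_C$ if and only if it can be written as $s\wedge dz_C$, where $s$ is a section of some $\HH^{j,0}_\tau\otimes\beta$. By Fubini's theorem, its $L^2$-norm for a K\"ahler metric on $X$ is a constant multiple of the $L^2$-norm of $s$. A holomorphic form extends from $X^0$ to $X$ if and only if it is locally square integrable. Thus (i) and (ii) follow from the orthogonal decomposition \eqref{isotypic}.

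For general $\beta$, the right-hand side of (ii) is all of $P_{\tau\otimes\beta}$, by (d). This module is non-zero, and it is indecomposable by Lemma \ref{module}(ii). This proves (iii).
\end{proof}

We call the local system in (iii) \emph{dominant} for $(B,\tau)$.

\heading{Components that are not dominant.}
By the decomposition theorem of Chen--Jiang \cite{cj}, in the form given in \cite[Theorem A]{pps}, the direct image of a canonical bundle under a morphism to $C$ is a direct sum of sheaves
\begin{equation}\label{summand}
\pi^*\G\otimes\beta_0^{-1}.
\end{equation}
Here $\pi:C\to C'=A/B'$ is the quotient map for some $B'\supseteq B$, the point $\beta_0\in\widehat C$ is torsion, and $\G$ is a non-zero $M$-regular sheaf on $C'$. All we need to know about such a sheaf is that $H^0(C',\G\otimes\beta')\ne0$ for every $\beta'\in\widehat{C'}$.

Apply this to the \'etale cover of $X$ defined by $\tau$. By the Krull--Schmidt theorem, and because $\pi^*\G$ and $\G$ have the same endomorphisms, each $\SS_\bU$ is also a direct sum of sheaves of the form \eqref{summand}.

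\begin{lemma}\label{degenerate}
Suppose that $\bN$ occurs but is not dominant, and let \eqref{summand} be a summand of $\SS_\bN$. Then $e=\dim B'/B$ is positive. Choose $\zeta\in\Lambda^eV_C$ with non-zero restriction to $B'/B$. For every $\beta'\in\widehat{C'}$, there is a form
\[ \Sigma\in P^{d-e}_\alpha,\qquad \alpha=\tau\otimes\beta_0\otimes\beta', \]
such that $\zeta\wedge\Sigma\in P^d_\alpha$ has a non-zero component along $\bN$.
\end{lemma}

\begin{proof}
If $e=0$, then $\bN$ would be dominant. A non-zero section of $\G\otimes\beta'$ gives a form $\psi\in P^d_\alpha$ in the component of $\bN$. Its cup product with $\bar\zeta$ is non-zero in $H^e(C,\pi^*(\G\otimes\beta'))$, as one sees by restricting to a fiber of $\pi$. This space is a summand of $H^e(C,p_*(\omega_X\otimes\alpha))$, which injects into $H^e(X,\omega_X\otimes\alpha)$ by Koll\'ar's splitting theorem \cite[Theorem 3.1]{kollar}. By Serre duality and Hodge symmetry, there is a form $\Sigma\in P_\alpha^{d-e}$ with
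\[ \int_X\psi\wedge\bar\zeta\wedge\overline\Sigma\ne0. \]
The assertion follows because the components of $P_\alpha^d$ are orthogonal.
\end{proof}

\section{The case of divisors}

We keep the assumption $q=d+1$. Our goal is to show that the scheme $Z$ is finite.

\heading{Components through the origin.}

\begin{proposition}\label{origin}
One has $I_\OO=\frakm$. Thus the origin is an isolated point of $Z$, and $H^0(X,\Omega^j_X)=\Lambda^jV$ for $0\le j\le d$.
\end{proposition}

\begin{proof}
Write $I=I_\OO$, and let $m$ be the degree of its generators, so that $I_m=H^d(X,\OO_X)$. The maps $\Lambda^jW\to H^j(X,\OO_X)$ for $j\le d$ define a morphism from the Koszul resolution of $\frakm$ to $\L_\OO$, which is non-zero in degree $d$. The induced map $\frakm\to I$ is multiplication by a homogeneous polynomial $g\ne0$ of degree $m-1$. The image of $\Lambda^dW$ in $I_m$ is $R_1\cdot g$. It suffices to prove that $m=1$: then $I=\frakm$, and the morphism of minimal resolutions is an isomorphism. So assume that $m\ge2$.

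\emph{Step 1: a derivative of $g$.} Let $I^\sat$ be the saturation of $I$. As $I$ has a linear resolution, $I^\sat$ agrees with $I$ in degrees $\ge m$. Hence $I^\sat_{m-1}$ embeds in the socle of $R/I$. The dimension of the socle is the last Betti number of $I$, namely $h^0(X,\OO_X)=1$. Since $\dim R_1\ge2$, it follows that $I^\sat_{m-2}=0$.

Thus some partial derivative $g'$ of $g$ does not lie in $I^\sat$. The support of $(I+(g'))/I$ then has a component of positive dimension, defined by an associated prime $\frakp$ of $R/I$. By Lemma \ref{ass}, this component is $W_C$ for some $C=A/B$ with $k\ge2$ and $c>0$, and $P^c_\beta\ne0$ for all $\beta\in\widehat C$.

Let $w\in W_C$ be small and general, and let $\OO_w$ be the analytic local ring of $W$ at $w$, with maximal ideal $\frakm_w$. By (d), the complex $\L_{\exp w}$ is defined over the subring $R_B=\Sym(W/W_C)^\vee$, whose maximal ideal $\frakm_B$ generates $\frakp$. Therefore $I\OO_w=J\OO_w$, where $J\subset R_B$ is an ideal with a linear resolution, generated in some degree $n$. In particular $J=J^\sat\cap\frakm_B^n$. A power of $\frakp$ multiplies $g'$ into $I\OO_w$, and so $g'\in J^\sat\OO_w$ by flatness. As $g'\notin I\OO_w$, we conclude that $g'\notin\frakp^n$. Hence
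\begin{equation}\label{order}
g\notin\frakp^{n+1}.
\end{equation}

Set $v=\bar w\in V_C$. We will show that
\begin{equation}\label{divisible}
\Lambda^dV\ \text{maps into}\ v\wedge H^0(X,\Omega^{d-1}_X).
\end{equation}
By conjugation, this says that $R_1\cdot g$ maps to zero in the fiber of $I$ at $w$. Then $g\in\frakm_wI\OO_w\subset\frakm_w^{n+1}$ for a Zariski dense set of $w\in W_C$, which contradicts \eqref{order}.

\emph{Step 2: an orthogonal complement.} Let $\bar S$ be a smooth projective model of $S$ mapping to $C$. We may assume that $f$ extends to a morphism $X\to\bar S$. Since $P^c_\beta\ne0$ for all $\beta$, the dominant local system for $(B,\OO)$ has $P^0_\bU\ne0$, and so it is the constant one. By the global invariant cycle theorem \cite[4.1.1]{deligne1}, $P^{k-1}_\CC$ is the image of the restriction map
\[ H^0(X,\Omega^{k-1}_X)\lra H^0(F,\omega_F). \]
Let $\delta$ be its dimension. Lemma \ref{decomposition}(iii) gives $h^d(X,\exp w)=\delta$. This number is also the dimension of the fiber of $I$ at $w$. Hence $v\wedge H^0(X,\Omega_X^{d-1})$ has codimension $\delta$ in $H^0(X,\omega_X)$.

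The space $H^0(\bar S,\omega_{\bar S}\otimes\beta)=H^0(C,\SS_\CC\otimes\beta)$ is non-zero for every $\beta\in\widehat C$. Therefore some non-zero $\sigma\in H^0(\bar S,\omega_{\bar S})$ deforms along the arc $\exp(tw)$, and so $w\cup\sigma=0$. Equivalently, $v\wedge\bar\sigma$ is zero in the cohomology of $\bar S$. The forms
\[ f^*\sigma\wedge s,\qquad s\in H^0(X,\Omega_X^{k-1}), \]
are consequently orthogonal to $v\wedge H^0(X,\Omega_X^{d-1})$. They span a space of dimension $\delta$, so they fill up the orthogonal complement.

\emph{Step 3: proof of \eqref{divisible}.} The space $\Lambda^dV$ is spanned by products $\mu_1\wedge\mu_2$, with $\mu_1\in\Lambda^{c-1}V_C$ and $\mu_2\in\Lambda^kV$. The projection formula gives
\[ \int_X\mu_1\wedge\mu_2\wedge f^*\bar\sigma\wedge\bar s\ =\ \pm\int_{\bar S}\mu_1\wedge f_*(\mu_2\wedge\bar s)\wedge\bar\sigma, \]
where $f_*(\mu_2\wedge\bar s)\in H^{1,0}(\bar S)$. Now $H^{1,0}(\bar S)=V_C$. Indeed, a holomorphic one-form on $\bar S$ pulls back to an element of $V=H^0(X,\Omega_X^1)$ that vanishes on $F$, and the image of $F$ generates $B$. Thus $\mu_1\wedge f_*(\mu_2\wedge\bar s)$ lies in $\Lambda^cV_C=v\wedge\Lambda^{c-1}V_C$, and the integral is zero. By Step 2, this proves \eqref{divisible}.
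\end{proof}

\begin{lemma}\label{unique}
Let $2\le k\le d$, and let $\tau$ be trivial. Suppose that $\bN$ occurs, is not constant, and satisfies $H^0(C,\SS_\bN)\ne0$. Then $\bN$ is dominant, and $\dim P_\bN^{k-1}=1$.
\end{lemma}

\begin{proof}
Suppose that $\bN$ is not dominant. Some summand \eqref{summand} of $\SS_\bN$ has a section. Then $\beta_0$ is pulled back from $C'$, and we may take it to be trivial. If $\dim C'>0$, Lemma \ref{degenerate} shows that $\widehat{C'}\subset Z$, contrary to Proposition \ref{origin}. If $C'$ is a point, the lemma gives a form $\Sigma\in H^0(X,\Omega_X^{k-1})$ such that $dz_C\wedge\Sigma$ has a non-zero component along $\bN$. This is impossible, since the restriction of $\Sigma$ to $F$ is invariant under monodromy.

So $\bN$ is dominant. As $c>0$, Proposition \ref{origin} shows that $\widehat C\not\subset Z$. Hence $\dim P^{k-1}_\bN=\dim P^d_\beta=1$ for general $\beta\in\widehat C$.
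\end{proof}

\heading{Translated components.}
A component of $Z$ that misses the origin puts strong restrictions on the untwisted variation $\bH^{k-1}$.

\begin{lemma}\label{rankone}
Let $2\le k\le d$, and suppose that there is a torsion point $\tau$ with $P^c_{\tau\otimes\beta}\ne0$ for all $\beta\in\widehat C$. Let $\bN$ be a non-constant local system that occurs in the untwisted variation $\bH^{k-1}$. Then $\E_\bN$ has rank one, and there is a non-zero vector $\xi_\bN\in T_0C$ such that the Higgs field of $\bN$ vanishes in the direction $\xi_\bN$ at every point of $S$.
\end{lemma}

\begin{proof}
The dominant local system for $(B,\tau)$ appears in $\bH^0_\tau$. Thus $\tau$ is trivial on $F$, the local system $\bT=\bH^0_\tau$ is unitary of rank one and is dominant, and $\bH^j_\tau=\bH^j\otimes\bT$. It follows that $\bN\otimes\bT$ occurs for $(B,\tau)$ and is not dominant. Apply Lemma \ref{degenerate} to one of the summands of $\SS_{\bN\otimes\bT}$. After replacing $\tau$ by $\tau\otimes\beta_0$, we may assume that $\beta_0$ is trivial.

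Fix a general $\beta'\in\widehat{C'}$, and set $\alpha=\tau\otimes\beta'$. We have two forms at our disposal. The first is the form $\Sigma\in P^{d-e}_\alpha$ of Lemma \ref{degenerate}. The second is a non-zero form $\sigma\in P^c_\alpha$ with $V_C\wedge\sigma=0$. It exists by Lemma \ref{decomposition}(ii), because $H^0(C,\SS_\bT\otimes\beta)\ne0$ for all $\beta$, by semicontinuity.

Now apply Lemma \ref{decomposition} to the pair $(B',\tau)$. Denote the corresponding fibration by $f':X'^{\,0}\to S'$, and its general fiber by $F'$; the latter has dimension $d'=k-1+e$. Let $\bU$ be the dominant local system on $S'$, and let $s$ span $H^0(C',\SS_\bU\otimes\beta')$. Since $P_\bU\cong P_\alpha$, we can write
\[ \Sigma=\varphi_1(s)\wedge dz_{C'},\qquad \sigma=\varphi_2(s)\wedge dz_{C'}, \]
where $\varphi_1\in P_\bU^{k-1}$, where $\varphi_2\in P^e_\bU$ is non-zero, and where $V_C\wedge\varphi_2=0$.

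After shrinking, $f'$ factors through a morphism $\tilde\pi:S\to S'$ with connected general fiber. This map is surjective on fundamental groups, so $\tilde\pi^*\bU$ is irreducible. Composing $\varphi_1$ with restriction from $F'$ to $F$ gives a morphism
\[ \varphi_1^F:\tilde\pi^*\bU\lra\bH^{k-1}_\tau. \]
Up to a non-zero constant, $\zeta\wedge\Sigma=\varphi_1^F(s)\wedge dz_C$, and this form has a non-zero component along $\bN\otimes\bT$. Hence $\varphi_1^F$ is injective, and $\bN\otimes\bT\cong\tilde\pi^*\bU$. By uniqueness, this is an isomorphism of variations of Hodge structure, up to renumbering. So any non-zero $\xi_\bN\in T_0(B'/B)$ has the required property.

It remains to show that $\E_\bU$ has rank one. Let $F\subset F'$ be general, and let $U$ be the fiber of $\E_\bU$ at the point $f'(F')$. For $x\in F$, consider the evaluation map
\[ \ev_x:P^{d'}_\bU\lra\Hom\bigl(U,\ (\omega_{F'}\otimes\tau)|_x\bigr). \]
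It kills $v\wedge P_\bU^{d'-1}$, where $v$ spans $N_x$. If $x$ is general, then so is $v$, by Lemma \ref{gauss}. Lemma \ref{module}(i) therefore shows that $\ev_x$ has rank at most one.

For $y\in U$, the twisted $e$-form $\varphi_2(y)$ on $F'$ is killed by $V_C$. On $F'\cap X^0$ it thus equals $\rho_y\,\zeta$, where $\rho_y$ is a holomorphic section of $\tau$ that depends linearly on $y$. Choose $\mu\in\Lambda^{k-1}V$ with non-zero restriction to $F$. For general $x\in F$ we have $\ev_x(\mu\wedge\varphi_2)\ne0$, and so $\ev_x(\zeta\wedge\varphi_1)$ is a multiple of $\ev_x(\mu\wedge\varphi_2)$. In other words,
\[ \rho_y(x)=0\quad\Longrightarrow\quad\varphi^F_1(y)\ \text{vanishes at}\ x. \]
But $\tau$ is trivial on the compact connected manifold $F$, so $\rho_y|_F=0$ is a single linear condition on $y$. If $\dim U\ge2$, some $y\ne0$ satisfies it. Then $\varphi_1^F(y)=0$, contradicting the injectivity of $\varphi_1^F$.
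\end{proof}

\begin{theorem}\label{divisor}
If $q=d+1$, then $Z$ is finite, and $X$ is birational to a theta divisor.
\end{theorem}

\begin{proof}
Suppose that $Z$ has a component of positive dimension. By Lemma \ref{ass} and conjugation, there is a pair $(B,\tau)$ satisfying the hypotheses of Lemma \ref{rankone}. From now on we work with the untwisted variation $\bH^{k-1}$ for this $B$.

\emph{Step 1: the Gauss image of a fiber.} Let $dz$ generate $\Lambda^qV$. For $\xi\in T_0A$, write
\[ a^*(\iota_\xi\,dz)=\nu(\xi)\wedge dz_C, \]
where $\nu(\xi)$ is a section of $\HH^{k-1,0}$. For $t\in S$ with fiber $F$, this gives a linear map $\nu_t:T_0A\to H^0(F,\omega_F)$. At a point $x\in F$ where $a$ is an immersion, $\nu_t(\xi)$ vanishes if and only if $\xi\in T_x$. In particular, $\nu_t$ is injective on $T_0B$ for general $t$.

The sections $\nu(b)$ with $b\in T_0B$ are the restrictions of the elements of $\Lambda^{k-1}V$. By Proposition \ref{origin} and the invariant cycle theorem, they span the constant part of \eqref{isotypic}. Dividing by this part, we obtain maps
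\[ \bar\nu_t:T_0C\lra H^0(F,\omega_F)/\nu_t(T_0B). \]
By Lemma \ref{unique}, the $\nu(\xi)$ have components in at most one non-constant summand $P^{k-1}_\bN\otimes\E_\bN$. This summand is a line bundle, by Lemmas \ref{unique} and \ref{rankone}. So $\bar\nu_t$ has rank at most one.

On the other hand, if $\xi\notin T_0B$, then $\bar\nu_t(\xi)\ne0$ for general $t$. Otherwise $a^*(\iota_\xi\,dz)$ would lie in $P^{k-1}_\CC\otimes H^0(C,\SS_\CC)$. The second factor is the space of $c$-forms on $X$ killed by $V_C$. By Proposition \ref{origin}, and since $c+1\le d$, it is spanned by $dz_C$. We would thus have $a^*(\iota_\xi\,dz)=a^*(\iota_b\,dz)$ for some $b\in T_0B$, contrary to the same proposition.

Now fix a general $t$. The kernel of $\bar\nu_t$ is defined by a single form $\eta\in V_C$, and $\eta(\xi_\bN)\ne0$ for each of the finitely many vectors $\xi_\bN$ in Lemma \ref{rankone}. Let $\Pi\subset V$ be the annihilator of $\ker\nu_t$. The projection $\Pi\to V/V_C$ is surjective with kernel $\CC\eta$, and $\Pi$ contains $N_x$ for general $x\in F$.

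\emph{Step 2: evaluation on a fiber of the Gauss map.} The Gauss map of $F$ in $B$ is a generically finite map $\gamma_F:F\dashrightarrow\PP(V/V_C)$. Let $u\in\Pi$ be general, and let $x_1,\dots,x_n$ be the points of $F$ that lie over the class of $u$. By Step 1,
\[ N_{x_i}=\CC\cdot(u-\lambda_i\eta) \]
for some $\lambda_i\in\CC$. By Lemma \ref{birational}, the $\lambda_i$ are pairwise distinct. Let $M$ be the image of the evaluation map
\[ H^0(F,\omega_F)\lra\bigoplus_{i=1}^n\ \omega_F|_{x_i}. \]
We claim that $M$ is stable under the diagonal operator $(\lambda_1,\dots,\lambda_n)$.

It is enough to consider a form $s$ in a single summand of \eqref{isotypic}. There is a vector $\xi\in T_0C$ with $\eta(\xi)=1$ such that the Higgs field in the direction $\xi$ kills $s$. Indeed, on the constant summand any direction will do, and on the others we take a multiple of $\xi_\bN$. Let $\Delta\subset S$ be a small disc through $t$, with a coordinate $\epsilon$ such that $\partial/\partial\epsilon=\xi$ at $t$, and let $X_\Delta=f^{-1}(\Delta)$. Up to sign, the Higgs field in the direction $\xi$ is the connecting homomorphism of
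\[ 0\lra d\epsilon\wedge\Omega_F^{k-2}\lra\Omega^{k-1}_{X_\Delta}|_F\lra\omega_F\lra0. \]
So $s$ lifts to a section $\tilde s$ of the middle term. Write
\[ u\wedge\tilde s=d\epsilon\wedge s',\qquad s'\in H^0(F,\omega_F). \]
On the tangent space to $X_\Delta$ at $x_i$, we have $u=\lambda_i\eta=\lambda_i\,d\epsilon$. Hence $s'(x_i)=\lambda_i\,s(x_i)$, which proves the claim.

\emph{Step 3: a trace.} If $b\in T_0B$ and $u(b)\ne0$, then $\nu_t(b)$ does not vanish at any $x_i$. As the $\lambda_i$ are distinct, Step 2 implies that $M$ is the whole space $\bigoplus\omega_F|_{x_i}$. But the trace under $\gamma_F$ of any $s\in H^0(F,\omega_F)$ is a holomorphic $(k-1)$-form on $\PP^{k-1}$, and is therefore zero. As in Abel's theorem, this is a non-trivial linear relation among the values $s(x_i)$. We have reached a contradiction, so $Z$ is finite.

By Serre duality, the loci $V^i(\omega_X)=\{\alpha\mid H^i(X,\omega_X\otimes\alpha)\ne0\}$ are now finite for all $i>0$. We conclude by a theorem of Pareschi \cite[Theorem 5.1]{pareschi}, in the form stated in \cite[Theorem 2.1]{jlt}: if $X$ is a desingularization of a subvariety that generates an abelian variety, if $\chi(\omega_X)=1$, and if $V^i(\omega_X)$ has no component of codimension $i+1$ for any $0<i<d$, then $X$ is birational to a theta divisor.
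\end{proof}

\section{Products of theta divisors}

\begin{proof}[Proof of Theorem \ref{A}]
We use induction on $d$. If $q=d+1$, which is automatic for $d=1$, we apply Theorem \ref{divisor}. Otherwise, Proposition \ref{split} shows that $X$ is birational to $X_1\times\dots\times X_r$, where $r\ge2$ and $X_i$ is a desingularization of $F_i$. The integers $\chi(\omega_{X_i})$ are non-negative and their product is $1$, so each is equal to $1$. The Albanese image of $X_i$ maps birationally onto $F_i$, and is therefore of general type. By induction, each $X_i$ is birational to a product of theta divisors.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
Theta divisors are normal with rational singularities \cite[Theorem 1]{el}. Hence a smooth model of $\prod\Theta_i$ has $\chi(\omega)=1$ and Albanese variety $\prod A_i$. This gives one implication.

Conversely, suppose that $\chi(\omega_X)=1$. Then $Y'$ is not fibered by tori, since that would force $\chi(\omega_X)=0$. The Albanese image of $X$ is birational to $Y'$, so it is of general type, and Theorem \ref{A} applies. The required homomorphism is $\Alb(X)\to A'$.
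\end{proof}

In the situation of Theorem \ref{A}, it follows that $Y$ is itself a product of exactly $q-d$ theta divisors. In particular $Y$ is normal, so the extra hypothesis in \cite{jlt} always holds for the Albanese image. It can fail for the subvarieties in Corollary \ref{B}.

\begin{example}
Let $\Gamma_1$ and $\Gamma_2$ be curves of genus two whose Jacobians contain the same elliptic curve $B$. Let $A'$ be the quotient of $J\Gamma_1\times J\Gamma_2$ by the diagonal copy of $B$. The surface $Y'=\Gamma_1+\Gamma_2$ in the abelian threefold $A'$ has finite stabilizer. It is therefore birational to $\Gamma_1\times\Gamma_2$, by \cite[Lemma 1.3]{jlt}. Thus $Y'$ is a divisor with Euler characteristic one that is not birational to a theta divisor, and by \cite{jlt} it is singular along a curve. This also shows that the arguments of \S4 must use the fact that $A$ is the Albanese variety. They do so in Step 3 of Proposition \ref{origin} and in Lemma \ref{birational}.
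\end{example}

\begin{remark}
Chen, Jiang and Tian \cite[Question 4.1]{cjt} ask whether the analogue of Corollary \ref{B} holds for every strong Hodge sheaf with $\chi=1$ on a subvariety of general type. Corollary \ref{B} answers their question for the direct image of the canonical bundle of a desingularization. We do not settle it for other Hodge sheaves.
\end{remark}

\end{document}
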